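\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\us{}\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\hX}{\widehat X}
\newcommand{\bOm}{\overline\Omega}

\begin{document}

\title{Propagation of convergence along compact analytic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the completion of a complex space along an arbitrary compact analytic subset.
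We prove that a reduced irreducible formal subspace converges as soon as one of its top-dimensional branches converges at one point.
We deduce the corresponding statements for formal morphisms and formal meromorphic functions.
This removes the Moishezon hypothesis from a theorem of Izumi, and extends Gabrielov's rank theorem from points to compact analytic sets.
The main tool is a Harnack inequality for truncated radii of convergence.
It requires neither algebraicity of the subset nor positivity of its normal bundle.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The completion of a complex space $X$ along an analytic subset $Z$ records all the infinitesimal neighborhoods of $Z$.
Many constructions proceed order by order, so they produce objects on this completion.
One then has to decide whether these objects converge.
They may diverge even when $Z$ is compact, for example because of small divisors \cite{Arnold}.

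In this paper, we ask whether a formal object along a compact connected set $Z$ can converge at one point and diverge at another.
The question originates in Gabrielov's work on formal relations between analytic functions \cite{Gabrielov}, where $Z$ is an exceptional divisor.
Izumi showed in 1992 that this cannot happen for formal functions when $Z$ is a Moishezon space \cite{Izumi}.
To the best of our knowledge, the case of a general compact set has remained open since.
Such a set may contain no curve, and carry no nonconstant meromorphic function.
We settle the general case, for morphisms and subspaces as well as for functions.

Let us fix the terminology.
We write $\hX$ for the completion of $X$ along $Z$.
A formal object is said to \emph{converge at a point} $y\in Z$ if its completion at $y$ comes from an analytic germ.
It is said to \emph{converge} if it comes from an analytic object on a neighborhood of $Z$.

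\begin{thm}[Theorem \ref{thm:maps}]\label{intro:maps}
Let $Z$ be a compact connected analytic subset of a reduced complex space $X$, which is irreducible at every point of $Z$.
Let $f$ be either a morphism from $\hX$ to a complex space, or a meromorphic function on $\hX$.
If $f$ converges at one point of $Z$, then $f$ converges.
\end{thm}

Passing to graphs, we deduce it from the following theorem on formal subspaces.

\begin{thm}[Theorem \ref{thm:main}, Corollary \ref{cor:irreducible}]\label{intro:main}
Let $Z$ be a compact analytic subset of a complex space $X$.
Let $\fY\subset\hX$ be a closed formal subspace of dimension $m\ge1$.
Then the convergent $m$-dimensional branches of $\fY$, at the various points of $Z$, are exactly the branches of a single analytic subset of a neighborhood of $Z$.
In particular, if $\fY$ is reduced and irreducible and has one such branch, then $\fY$ converges.
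\end{thm}

\begin{cor}[Corollary \ref{cor:rank}]\label{intro:rank}
Let $Z\subset X$ be as in Theorem \ref{intro:main}.
Let $\varphi\colon(S,s)\to X$ be a holomorphic map of generic rank $m\ge1$ from an irreducible germ, with $\varphi(s)\in Z$.
If $\varphi$ factors through an $m$-dimensional closed formal subspace of $\hX$, then it factors through an $m$-dimensional closed analytic subset of a neighborhood of $Z$.
\end{cor}

When $Z$ is a point, Corollary \ref{intro:rank} is Gabrielov's rank theorem, which we use in the proof.

Our method also applies to divergent series.
Along a smooth compact connected hypersurface, we show that the coefficients of a formal morphism grow at the same rate everywhere.
Moreover, convergence can be tested on a non-pluripolar set of transversal discs (Theorem \ref{thm:quantitative}).

\begin{rem}
Compactness cannot be omitted.
The series $\sum_k \exp(k^2z)w^k$ is a formal function along $\C\times\{0\}\subset\C^2$.
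It converges where $\operatorname{Re}z<0$ and diverges where $\operatorname{Re}z>0$.
\end{rem}

Let us describe the proof.
After a blowup, $Z$ is a divisor.
Away from a discriminant, $\fY$ is then parametrized by Puiseux series $\sum a_k(z)t^k$.
We consider the plurisubharmonic functions $\max_{1\le k\le n}\frac1k\log|a_k|$.
Their definition depends on coordinates, but a change of coordinates affects their local suprema by an amount bounded independently of $n$.
The poles along the discriminant are absorbed by a correction which is also independent of $n$.
Compactness then yields a Harnack inequality which is uniform in $n$.
This is the content of Section \ref{sec:sheets}.
In Section \ref{sec:theorems}, we cross the discriminant with the help of Gabrielov's theorem.

\medskip
\paragraph{\textbf{Related works}}

The closest earlier result is Izumi's theorem \cite{Izumi} recalled above.
Gabrielov's rank theorem \cite{Gabrielov} was revisited by Tougeron \cite{Tougeron} and by Belotto da Silva, Curmi and Rond \cite{BCR}.
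Their arguments propagate convergence along the exceptional curve of a blowup.
We borrow from this circle of ideas the use of Puiseux series with linearly growing denominators.

Commichau and Grauert \cite{CG} and Hirschowitz \cite{Hirschowitz} proved convergence theorems for formal isomorphisms under positivity assumptions on the embedding.
Here, convergence at one point takes the place of positivity.

The study of radii of convergence through plurisubharmonic functions goes back to Hartogs; see P\'erez-Marco \cite{PM} for dichotomies involving pluripolar sets.
The comparison of two nested coverings of a compact space is the classical device of Cartan and Serre \cite{CS} and of Siegel \cite{Siegel}.

\section{Formal subspaces}

\subsection{Notations}

Complex spaces are Hausdorff and second countable.
Analytic germs are reduced.
We denote by $\hO_{X,y}$ the completion of $\cO_{X,y}$ at its maximal ideal.
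Recall that $\hO_{A,y}$ is a domain when the germ $(A,y)$ is irreducible.

Let $Z\subset X$ be a closed analytic subset with ideal $I_Z$.
We put $\cO_{\hX}=\varprojlim\cO_X/I_Z^k$, and we use the following facts from \cite{Bingener}.
The sheaf of rings $\cO_{\hX}$ is coherent.
Its stalk at $y\in Z$ is a noetherian local ring with completion $\hO_{X,y}$.
In particular, $\cO_{\hX,y}\to\hO_{X,y}$ is faithfully flat.

A \emph{closed formal subspace} $\fY\subset\hX$ is given by a coherent ideal $\cI\subset\cO_{\hX}$.
Its support $|\fY|$ is an analytic subset of $Z$.
We put
\[\hO_{\fY,y}=\hO_{X,y}/\cI_y\hO_{X,y},\qquad \dim\fY=\sup_y\dim\hO_{\fY,y}.\]
We call $\fY$ \emph{reduced} if $\cI$ is radical, and \emph{irreducible} if $\cI$ is not the intersection of two strictly larger coherent ideals.

\subsection{The convergent part}

In this section, $\fY$ is a closed formal subspace of dimension at most $m$, with $m\ge1$.

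\begin{defin}
Let $y\in Z$.
A map of germs $\varphi\colon(S,s)\to(X,y)$ \emph{factors through} $\fY$ if $\cI_y$ maps to zero in $\hO_{S,s}$.
A germ $A\subset(X,y)$ \emph{lies in} $\fY$ if its inclusion factors through $\fY$.
We denote by $C_y(\fY)$ the union of the irreducible $m$-dimensional germs at $y$ which lie in $\fY$.
\end{defin}

The union is finite, because these germs give distinct minimal primes of $\hO_{\fY,y}$.

\begin{lem}\label{lem:open}
If a germ $(A,y)$ lies in $\fY$, then a small representative of $A$ lies in $\fY$ at every point of $A\cap Z$.
\end{lem}
\begin{proof}
Let $I_A$ be the ideal of a representative.
Faithful flatness gives $\cI_y\subset I_A\cO_{\hX,y}$.
Since $\cI$ is of finite type, the inclusion persists near $y$.
\end{proof}

\begin{thm}[Gabrielov \cite{Gabrielov}, cf.\ \cite{BCR}]\label{thm:gabrielov}
Let $\varphi\colon(S,s)\to(X,y)$ be a holomorphic map from an irreducible germ, of generic rank $r$.
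Put
\[r^F=\dim\hO_{X,y}/\ker\widehat\varphi^*,\qquad r^A=\dim\cO_{X,y}/\ker\varphi^*.\]
Then $r\le r^F\le r^A$.
If $r=r^F$, then $r=r^A$.
\end{thm}

\begin{cor}\label{cor:local}
Assume that $\varphi$ has generic rank $m$ and factors through $\fY$.
Then $\varphi$ maps $(S,s)$ into $C_y(\fY)$.
\end{cor}
\begin{proof}
We have $m\le r^F\le\dim\fY\le m$.
So $\ker\varphi^*$ defines an irreducible germ $A$ of dimension $m$.
The primes $I_A\hO_{X,y}\subset\ker\widehat\varphi^*$ have the same dimension, hence they are equal.
Therefore $A$ lies in $\fY$.
\end{proof}

\section{Sheets along a divisor}\label{sec:sheets}

In this section, we prove the main estimate.
We work under the following assumption.

\begin{enumerate}
\item[$(*)$] $Z$ is an effective Cartier divisor of $X$, and the support $D=|\fY|$ is compact of dimension at most $m-1$.
\end{enumerate}

It implies that $\dim\fY\le m$.

\subsection{Charts}

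\begin{defin}
A \emph{chart} $\alpha$ consists of an open subset $X_\alpha\subset X$ and a closed embedding
\[(z,w,x)\colon X_\alpha\longrightarrow U\times\Delta\times V\subset\C^{m-1}\times\C\times\C^N\]
into a product of polydiscs, satisfying the following conditions:
\begin{enumerate}[(i)]
\item $w$ is an equation of $Z$;
\item $z\colon D\cap X_\alpha\to U$ is finite;
\item for $1\le\nu\le N$, there is a monic polynomial $P_\nu\in\cO(U)[[w]][T]$ such that $P_\nu(z,w,x_\nu)$ is a section of $\cI$.
\end{enumerate}
\end{defin}

We add the subscript $\alpha$ when several charts are involved.
By (ii), the set $D\cap X_\alpha$ is closed and analytic in $U\times\{0\}\times\C^N$.

\begin{lem}
Every point $y\in D$ belongs to a chart.
\end{lem}
\begin{proof}
Choose a local embedding $x$ and a local equation $w$.
Since $\dim D\le m-1$, there are $m-1$ functions $z$ vanishing at $y$ such that $y$ is isolated in $D\cap z^{-1}(0)$.
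Choosing first $V$ and then $U$ small enough, we obtain (i) and (ii).

Let $\cB_k$ be the direct image under $z$ of $\cO_{\hX}/(\cI,w^k)$.
It is a coherent $\cO_U$-module.
After shrinking $U$, the module $\cB_1$ is generated by finitely many global sections.
The kernel of $\cB_{k+1}\to\cB_k$ is a quotient of $\cB_1$, via multiplication by $w^k$.
By Cartan's theorem B, the chosen sections lift to $\varprojlim\Gamma(U,\cB_k)$, and the lifts generate it over $\cO(U)[[w]]$.
So each $x_\nu$ satisfies a monic equation modulo $(\cI,w^k)$ for all $k$ simultaneously.
Krull's intersection theorem gives (iii).
\end{proof}

We fix a finite set of charts, and polydiscs $U'_\alpha\Subset U_\alpha$, such that the open sets $X'_\alpha=X_\alpha\cap z_\alpha^{-1}(U'_\alpha)$ cover $D$.

\subsection{Families of sheets}

By Corollary \ref{cor:eisenstein}, we can fix an integer $e\ge1$, common to all the charts, and the following data in each chart:
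\begin{enumerate}[(i)]
\item a nonzero function $h\in\cO(U)$;
\item a finite branched covering $p\colon\widetilde U\to U$, with $\widetilde U$ normal, which is unramified over $U^\circ=\{h\ne0\}$;
\item factorizations $P_\nu(z,t^e,T)=\prod_j(T-\xi_{\nu j})$, where each $\xi_{\nu j}$ has the form $\sum_{k\ge0}a_kt^k$ with $h^ka_k\in\cO(\widetilde U)$.
\end{enumerate}

\begin{defin}
Let $y\in D\cap X_\alpha$ be a point with $z_0=z(y)\in U^\circ$.
An \emph{$\alpha$-sheet centered at $y$} is a local $\C$-algebra homomorphism
\[\hO_{\fY,y}\longrightarrow\C[[z-z_0,t]],\qquad z\mapsto z,\quad w\mapsto t^e.\]
We identify it with the image $\xi\in\C[[z-z_0,t]]^N$ of $x$.
It is \emph{convergent} if $\xi$ is.
\end{defin}

The $\nu$-th component of a sheet is a root of $P_\nu$ in a domain.
So for any $\omega\in p^{-1}(z_0)$, the sheet is the expansion at $\omega$ of one of the finitely many tuples $(\xi_{1j_1},\dots,\xi_{Nj_N})$.

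\begin{lem}\label{lem:continuation}
Let $\xi=\sum a_kt^k$ be such a tuple, and let $\Omega$ be a connected component of $p^{-1}(U^\circ)$.
If $\xi$ defines a sheet at one point of $\Omega$, then it does so at every point of $\Omega$.
\end{lem}
\begin{proof}
Put $\iota=(p,0,a_0)$.
Let $\cI^\sharp$ be the preimage of $\cI$ in $\cO_{U\times V}[[w]]$.
Any local equation of $D$ has a power in $(\cI^\sharp,w)$.
Hence $\iota$ maps a neighborhood of the given point into $D$, and so $\iota(\Omega)\subset D$.

Let $\omega\in\Omega$, and choose finitely many generators of $\cI^\sharp$ near $\iota(\omega)$.
Substituting $w=t^e$ and $x=\xi$, we obtain series in $t$ whose coefficients are holomorphic on a common connected neighborhood of $\omega$.
Their expansions vanish at one point of this neighborhood if and only if they vanish at all of its points.
So the condition is open and closed in $\Omega$.
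\end{proof}

\begin{defin}
A \emph{family} is a triple $F=(\alpha,\Omega,\xi)$ as in Lemma \ref{lem:continuation}, such that $\xi$ defines a sheet at every point of $\Omega$.
We denote by $\bOm$ the closure of $\Omega$ in $\widetilde U$; it is a connected component of $\widetilde U$.
For $n\ge1$, we put
\[u_{F,n}=\max\Bigl(0,\ \max_{1\le k\le n}\tfrac1k\log|h^ka_k|\Bigr),\]
where $|\cdot|$ is the maximum norm on $\C^N$.
\end{defin}

There are finitely many families, and every sheet belongs to one of them.
The function $u_{F,n}$ is continuous on $\bOm$ and plurisubharmonic on $\Omega$.
The map $\iota=(p,0,a_0)\colon\bOm\to D\cap X_\alpha$ is finite.

\subsection{Change of charts}

\begin{defin}
An $\alpha$-sheet and a $\beta$-sheet with the same center $y$ are \emph{linked} if there is an isomorphism of their target rings compatible with the maps from $\hO_{\fY,y}$.
\end{defin}

\begin{lem}\label{lem:change}
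Let $F=(\alpha,\Omega,\xi)$ be a family.
Let $\omega\in\Omega$ be a point with $y=\iota(\omega)\in X_\beta$.
\begin{enumerate}[(i)]
\item Assume that $\gamma=z_\beta\circ\iota$ is a local biholomorphism at $\omega$, and that $h_\beta(\gamma(\omega))\ne0$.
Then the sheet of $F$ at $\omega$ is linked to a $\beta$-sheet.
\item Assume that the sheet of $F$ at $\omega$ is linked to the sheet of a family $F'=(\beta,\Omega',\xi')$ at $\omega'$.
For every neighborhood $W\Subset\Omega$ of $\omega$, there are a neighborhood $W'$ of $\omega'$ and a constant $C$ such that
\[\sup_{W'}u_{F',n}\le\sup_Wu_{F,n}+C\qquad\text{for all }n.\]
\end{enumerate}
\end{lem}
\begin{proof}
We use $z$ as a coordinate near $\omega$, and put $z_0=p(\omega)$.
Near $y$, we have on $X$
\[z_\beta=\Phi(z,w,x),\qquad w_\beta=w\,H(z,w,x)^e,\qquad x_\beta=\Psi(z,w,x),\]
where $\Phi,H,\Psi$ are holomorphic near $y$ in $\C^{m+N}$, and $H(y)\ne0$.
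For a tuple $\eta(z,t)$ with $\eta(z,0)=a_0(z)$, we put
\[\sigma_\eta(z,t)=\bigl(\Phi(z,t^e,\eta),\ t\,H(z,t^e,\eta)\bigr).\]
Its Jacobian determinant at $(z_0,0)$ equals $H(y)\det d\gamma(z_0)$.
When this is nonzero, we define
\[\eta^\dagger(z',t')=\Psi(z,t^e,\eta)\circ\sigma_\eta^{-1}.\]
The class of $\eta^\dagger$ modulo $t'^{\,n+1}$ depends only on the class of $\eta$ modulo $t^{n+1}$.
Under the assumptions of (i), the tuple $\xi^\dagger$ is a $\beta$-sheet linked to $\xi$.

Let us prove (ii).
The linking isomorphism sends $z'$ to $\Phi(z,t^e,\xi)$, and $t'^{\,e}$ to $t^eH(z,t^e,\xi)^e$.
After multiplying $H$ by a root of unity, it is therefore given by $\sigma_\xi$.
So $\det d\gamma(z_0)\neq0$ and $\xi'=\xi^\dagger$.
Put
\[\rho=\max\Bigl(1,\max_{1\le k\le n}\sup_W|a_k|^{1/k}\Bigr),\qquad \eta=\sum_{k=0}^na_kt^k,\]
and rescale by $t=\tau/\rho$, $t'=\tau'/\rho$.
For $z\in W$ and $|\tau|\le1/2$, we have
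\[|t^e|\le|\tau|,\qquad|\eta-a_0|\le2|\tau|.\]
So there is a polydisc $Q$ centered at $(z_0,0)$ in the variables $(z,\tau)$, independent of $n$, on which $(z,t^e,\eta)$ stays in a fixed compact subset of the domain of $\Phi,H,\Psi$.

In the rescaled variables, $\sigma_\eta$ is the map $g_n=(\Phi,\tau H)$.
The maps $g_n$ are uniformly bounded on $Q$.
At the center, they all have the same value and the same nonzero Jacobian determinant.
By Cauchy's estimates and the inverse function theorem, they admit inverses with values in $Q$ on a polydisc $W'\times\{|\tau'|<\delta\}$ independent of $n$.
We may assume $\delta\le1$ and $W'\Subset\Omega'$.

On this polydisc, $\eta^\dagger=\Psi\circ g_n^{-1}$ is bounded by a constant $C_0\ge1$ independent of $n$.
Write $\xi'=\sum a'_kt'^{\,k}$.
Since $\eta^\dagger\equiv\xi'$ modulo $t'^{\,n+1}$, Cauchy's estimates give
\[\sup_{W'}|a'_k|\le C_0(\rho/\delta)^k\qquad(1\le k\le n).\]
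Finally, $\log|h_\alpha|$ and $\log|h_\beta|$ are bounded on $W$ and $W'$ respectively.
This proves (ii).
\end{proof}

\subsection{The Harnack inequality}

We say that two families are \emph{adjacent} if they contain linked sheets.
This relation is symmetric.

\begin{prop}\label{prop:harnack}
Let $F_0=(\alpha_0,\Omega_0,\xi_0)$ be a family, and let $E\Subset\Omega_0$ be a non-pluripolar subset.
Let $F=(\alpha,\Omega,\xi)$ be a family joined to $F_0$ by a chain of adjacent families.
For every compact subset $K\subset\bOm$, there is a constant $C$ such that
\[\sup_Ku_{F,n}\le\sup_Eu_{F_0,n}+C\qquad\text{for all }n.\]
\end{prop}
\begin{proof}
Let $\mathcal F$ be the set of families joined to $F_0$.
For $F\in\mathcal F$, let $K_F\subset\bOm$ be the preimage of the closure of $U'_\alpha$.
It is compact.
We put
\[M_n=\max_{F\in\mathcal F}\ \sup_{K_F}u_{F,n},\qquad L_n=\sup_Eu_{F_0,n}.\]
Both numbers are finite.
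All the constants below are independent of $n$.

\emph{Step 1.}
We claim that for every $F\in\mathcal F$ and every compact $K\subset\bOm$,
\begin{equation}\label{eq:upper}
\sup_Ku_{F,n}\le M_n+C.
\end{equation}
Applying Lemma \ref{lem:max} to the components of the $h^ka_k$, we may assume that $K\subset\Omega$.
So it suffices to prove the bound near a point $\omega\in\Omega$.

Choose $\beta$ with $\iota(\omega)\in X'_\beta$, and a connected open neighborhood $S\subset\Omega$ of $\omega$ with $\iota(S)\subset X'_\beta$.
The map $\gamma=z_\beta\circ\iota\colon S\to U'_\beta$ has finite fibers, and its source and target have the same dimension.
Therefore
\[B=\{\det d\gamma=0\}\cup\{h_\beta\circ\gamma=0\}\]
is a nowhere dense analytic subset of $S$.

By Lemma \ref{lem:change}(i), the sheet at any point $\omega_1\in S\setminus B$ is linked to the sheet of some family $F'\in\mathcal F$ at a point over $U'_\beta$.
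That point is interior to $K_{F'}$.
We apply Lemma \ref{lem:change}(ii) with the roles of $F$ and $F'$ exchanged, and obtain \eqref{eq:upper} on a neighborhood of $\omega_1$.
So \eqref{eq:upper} holds on compact subsets of $S\setminus B$.
By Lemma \ref{lem:max}, it holds on compact subsets of $S$.
This proves the claim.

\emph{Step 2.}
Let $F\in\mathcal F$.
We call a subset $A\subset\bOm$ \emph{controlled} if there are constants $\delta\in(0,1]$ and $C$ such that
\[\sup_Au_{F,n}\le\delta L_n+(1-\delta)M_n+C\qquad\text{for all }n.\]
Suppose that some non-pluripolar subset $A\Subset\Omega$ is controlled.
We claim that every compact subset $K\subset\bOm$ is then controlled.
By Lemma \ref{lem:max}, we may assume that $K\subset\Omega$.
Choose a connected open subset $G\Subset\Omega$ containing $K$ and $A$.
Lemma \ref{lem:two} gives $\delta'\in(0,1]$ such that
\[\sup_Ku_{F,n}\le\delta'\sup_Au_{F,n}+(1-\delta')\sup_Gu_{F,n}.\]
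We bound the last supremum by \eqref{eq:upper}.
So $K$ is controlled, with constant $\delta\delta'$.

\emph{Step 3.}
The set $E$ is controlled, with $\delta=1$.
By Step 2, so are all the compact subsets of $\bOm_0$.
By Lemma \ref{lem:change}(ii), every family adjacent to $F_0$ contains a nonempty controlled open set, and Step 2 applies again.
Continuing along chains, we find that $K_F$ is controlled for every $F\in\mathcal F$, with constants $\delta_F$ and $C_F$.

For a given $n$, take a family $F$ realizing the maximum $M_n$.
We obtain
\[M_n\le\delta_FL_n+(1-\delta_F)M_n+C_F.\]
Hence $M_n\le L_n+\max_{F\in\mathcal F}C_F/\delta_F$.
Combining this with \eqref{eq:upper} completes the proof.
\end{proof}

\begin{cor}\label{cor:wedge}
Let $F=(\alpha,\Omega,\xi)$ be a family containing a convergent sheet.
Then
\[\varphi_F(\omega,s)=\Bigl(p(\omega),\ (h(p(\omega))s)^e,\ \sum_k(h^ka_k)(\omega)s^k\Bigr)\]
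defines a holomorphic map to $X$ from a neighborhood of $\bOm\times\{0\}$ in $\bOm\times\C$.
At every point of $\bOm\times\{0\}$, it has generic rank $m$ and factors through $\fY$.
\end{cor}
\begin{proof}
The functions $u_{F,n}$ are uniformly bounded on a nonempty open subset of $\Omega$.
By Proposition \ref{prop:harnack}, they are uniformly bounded on every compact subset of $\bOm$.
So the series converges near $\bOm\times\{0\}$.
The first $m$ components of $\varphi_F$ already have generic rank $m$.

The pullback of a local section of $\cI^\sharp$ is a series in $s$ with coefficients holomorphic on an open subset of $\bOm$.
These coefficients vanish on $\Omega$, where $\varphi_F$ is a sheet up to the substitution $t=hs$.
So they vanish by density.
This applies in particular to the equations of $X$.
\end{proof}

\section{Convergence theorems}\label{sec:theorems}

\subsection{Formal subspaces}

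\begin{thm}\label{thm:main}
Let $Z$ be a compact analytic subset of a complex space $X$.
Let $\fY\subset\hX$ be a closed formal subspace of dimension at most $m$, with $m\ge1$.
There is a closed analytic subset $Y$ of an open neighborhood of $Z$ such that $(Y,y)=C_y(\fY)$ for every $y\in Z$.
\end{thm}
\begin{proof}
\emph{We first assume $(*)$.}
For $y\in Z$, let $A_y$ be a small representative of $C_y(\fY)$.
It suffices to prove that $(A_y,y')=C_{y'}(\fY)$ for all $y'\in Z$ near $y$.
Indeed, the germs $C_y(\fY)$ then form a section over $Z$ of the sheaf of germs of analytic subsets, and a section over a compact set extends to a neighborhood.

The assertion is clear if $y\notin D$.
The inclusion $(A_y,y')\subset C_{y'}(\fY)$ is Lemma \ref{lem:open}.
For the converse, fix one of our charts $\alpha$ containing $y$.

Let $F$ be a family in this chart which contains a convergent sheet.
Since $\bOm\times\C$ is normal, Corollaries \ref{cor:wedge} and \ref{cor:local} show that $\varphi_F$ maps a neighborhood of $\iota^{-1}(y)\times\{0\}$ into $A_y$.
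The map $\iota$ is proper, and there are finitely many families.
So there is an open neighborhood $W\subset X_\alpha$ of $y$ such that every convergent $\alpha$-sheet centered in $W$ takes its values in $A_y$.

Now let $A$ be an irreducible $m$-dimensional germ at $y'\in W\cap Z$ which lies in $\fY$.
By Lemma \ref{lem:open}, we have $A\cap Z\subset D$.
Hence $(z,w)$ exhibits a small representative of $A$ as a finite branched covering of a polydisc.
Choose $z_0\in U^\circ$ close to $z(y')$, such that the branch locus is contained in $\{w=0\}$ near $(z_0,0)$.
Over a neighborhood of this point, a component of $A$ has a convergent parametrization $x=\eta(z,w^{1/e'})$ for some $e'\ge1$.
The components of $\eta$ are roots of the $P_\nu$.
So they are series in $w^{1/e}$, and $\eta$ is a convergent sheet.

Its center can be taken arbitrarily close to $y'$.
Therefore $A\cap A_y$ has dimension $m$ at points arbitrarily close to $y'$, and hence at $y'$.
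Since $A$ is irreducible, we obtain $A\subset(A_y,y')$.

\emph{We now turn to the general case.}
Let $\pi\colon X'\to X$ be the blowup of $I_Z$, with exceptional divisor $Z'$, and let $\hX'$ be the completion along $Z'$.
For a local equation $w$ of $Z'$, put
\[\cI'=\bigcup_k\,(\cI\cO_{\hX'}:w^k).\]
The ideals in this union are coherent.
At any stalk, two consecutive ones agree.
They then agree on a neighborhood, and so do all the following ones.
So $\cI'$ defines a closed formal subspace $\fY'$.

Let $y'\in|\fY'|$ and $y=\pi(y')$.
Saturation commutes with flat base change.
Hence $\hO_{\fY',y'}$ is a completed local ring of the blowup of $\operatorname{Spec}\hO_{\fY,y}$ along $I_Z$.
It has dimension at most $m$, and $w$ is a nonzerodivisor in it.
So $\fY'$ satisfies $(*)$.

Let $Y'$ be the analytic set attached to $\fY'$ by the first part of the proof.
Since $\pi$ is proper, we may assume that $Y'$ is closed in the preimage of a neighborhood of $Z$, and of pure dimension $m$.
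No branch of $Y'$ is contained in $Z'$.
By Remmert's theorem, $Y_1=\pi(Y')$ is analytic, of pure dimension $m$.
Let $Y_2$ be the union of the $m$-dimensional irreducible components of $|\fY|$.
We claim that $Y=Y_1\cup Y_2$ has the required property.

Let $A$ be a component of $C_y(\fY)$.
If $A\subset Z$, then $A\subset|\fY|$ by Lemma \ref{lem:open}, so $A\subset Y_2$.
Otherwise, let $A'$ be any branch of the strict transform of $A$ at a point $y'$ over $y$.
In the domain $\hO_{A',y'}$, the ideal $\cI$ vanishes and $w$ does not.
So $A'$ lies in $\fY'$.
It follows that $A\subset Y_1$.

Conversely, $Y_2$ clearly lies in $\fY$.
Let $A$ be a branch of $Y_1$ at $y$.
By properness, some branch $A'$ of $Y'$, at a point $y'$ over $y$, maps into $A$ with generic rank $m$.
The inequality $r\le r^F$ of Theorem \ref{thm:gabrielov} shows that $\hO_{A,y}\to\hO_{A',y'}$ is injective.
Since $\cI$ vanishes in the target, $A$ lies in $\fY$.
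\end{proof}

\begin{cor}\label{cor:irreducible}
Assume moreover that $\fY$ is reduced and irreducible, and that $C_y(\fY)$ is nonempty for some $y$.
Then $\fY$ is the completion of $Y$.
\end{cor}
\begin{proof}
Put $\cJ=I_Y\cO_{\hX}$ and $\cK=(\cI:\cJ)$.
Both are coherent ideals containing $\cI$.
Since $(\cJ\cap\cK)^2\subset\cI$, we have $\cJ\cap\cK=\cI$.
The image of $\cJ$ in $\hO_{\fY,y}$ is contained in a minimal prime, so it has a nonzero annihilator.
By flatness, $\cK\ne\cI$.
Irreducibility gives $\cJ=\cI$.
\end{proof}

\begin{cor}\label{cor:rank}
Let $\varphi\colon(S,s)\to X$ be a map of generic rank $m$ from an irreducible germ, which factors through $\fY$.
Then it factors through $Y$.
\end{cor}
\begin{proof}
Combine Corollary \ref{cor:local} and Theorem \ref{thm:main}.
\end{proof}

\subsection{Formal morphisms and meromorphic functions}

A morphism from $\hX$ to a complex space is a compatible system of holomorphic maps from the infinitesimal neighborhoods of $Z$.
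A meromorphic function on $\hX$ is a section of the sheaf of total fractions of $\cO_{\hX}$.

\begin{thm}\label{thm:maps}
Let $Z$ be a compact connected analytic subset of a reduced complex space $X$, which is irreducible at every point of $Z$.
\begin{enumerate}[(i)]
\item A morphism $f\colon\hX\to M$ to a complex space which converges at one point comes from a holomorphic map on a neighborhood of $Z$.
\item A meromorphic function $f$ on $\hX$ which converges at one point comes from a meromorphic function on a neighborhood of $Z$.
\end{enumerate}
\end{thm}
\begin{proof}
The space $X$ has constant dimension $m$ along $Z$, and we may assume $m\ge1$.
Let $Z_0\subset Z$ be the set of points where $f$ converges.
Since $\cO_{\hX,y}\to\hO_{X,y}$ is injective, an analytic germ representing $f$ at $y$ also represents it at nearby points.
So $Z_0$ is open.
If $Z_0=Z$, these germs glue on a neighborhood of $Z$.
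It suffices therefore to prove that $Z_0$ is closed.

(i) We complete $X\times M$ along the graph of $f|_Z$.
The graph of $f$ is a closed formal subspace $\fY$, whose completed local ring at $(y,f(y))$ is the $m$-dimensional domain $\hO_{X,y}$.
Let $Y$ be given by Theorem \ref{thm:main}.
If $y\in Z_0$, then $(y,f(y))\in Y$.

Conversely, let $A$ be a branch of $Y$ at $(y,f(y))$.
The surjection $\hO_{X,y}\to\hO_A$ is an isomorphism for dimension reasons.
So $A\to(X,y)$ is an isomorphism of germs, and $A$ is the graph of a holomorphic germ representing $f$.
Thus $Z_0=\{y\in Z\mid(y,f(y))\in Y\}$ is closed.

(ii) We complete $X\times\bP^1$ along $Z\times\bP^1$.
Write locally $f=g_1/g_0$.
Let $\fY$ be defined by the saturation of $(g_0T_1-g_1T_0)$ with respect to $g_0$.
This ideal is coherent, as in the proof of Theorem \ref{thm:main}.
The completed local rings of $\fY$ over $y$ are those of the closure $\Gamma_y\subset\bP^1_{\hO_{X,y}}$ of the graph of $f$.
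So the definition does not depend on $g_0,g_1$, and $\dim\fY\le m$.

Let $Y$ be given by Theorem \ref{thm:main}.
We claim that $Z_0$ is the projection of the compact set $Y\cap(Z\times\bP^1)$.
If $y\in Z_0$, then $Y$ clearly meets $\{y\}\times\bP^1$.

Conversely, let $A$ be a branch of $Y$ at a point over $y$.
By the relative theorem A of Grauert and Remmert \cite{GR}, the sheaf $I_Y(d)$ is generated by its sections near $\{y\}\times\bP^1$ for $d\gg0$.
Since $\dim Y<m+1$, there is a nonzero homogeneous polynomial $Q\in\cO_{X,y}[T_0,T_1]$ vanishing on $A$.
The germ $A$ gives a minimal prime of a completed local ring of $\Gamma_y$.
By flatness, this prime lies over the generic point of $\Gamma_y$.
Hence $Q(1,f)=0$.

So $af$ is integral over $\cO_{X,y}$ for some nonzero $a\in\cO_{X,y}$.
Let $R$ be the normalization of $\cO_{X,y}$.
It is a local analytic algebra.
Its completion is normal, and has the same fraction field as $\hO_{X,y}$.
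Thus $af\in\widehat R$.
By Artin's theorem \cite{Artin}, a root in $\widehat R$ of a polynomial over $R$ is a limit of roots in $R$.
A monic polynomial has finitely many roots in the domain $\widehat R$.
So $af\in R$, and $y\in Z_0$.
\end{proof}

\subsection{Growth of the coefficients}

\begin{thm}\label{thm:quantitative}
Let $Z$ be a smooth compact connected hypersurface of a complex manifold $X$.
Let $f\colon\hX\to M$ be a morphism to a complex manifold.
Let $\sum a_k(z)w^k$ and $\sum a'_k(z')w'^{\,k}$ be the expansions of $f$ in two systems of local coordinates on $X$ and $M$, where $w$ and $w'$ are equations of $Z$.
Let $E$ be a non-pluripolar relatively compact subset of the domain of $z$, and $K$ a compact subset of the domain of $z'$.
There is a constant $C$ such that, for all $n$,
\[\max_{1\le k\le n}\sup_K|a'_k|^{1/k}\le C\max\Bigl(1,\ \max_{1\le k\le n}\sup_E|a_k|^{1/k}\Bigr).\]
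In particular, if $\sum a_k(z)w^k$ has a positive radius of convergence for every $z$ in a non-pluripolar set, then $f$ converges.
\end{thm}
\begin{proof}
The graph of $f$, in the completion of $X\times M$ along $Z\times M$, satisfies $(*)$ with $m=\dim X$.
Small products of coordinate polydiscs are charts, with $P_\nu=T-f_\nu$.
So we can take $e=1$, $h=1$ and $\widetilde U=U$.
Each chart has exactly one family, and two families are adjacent whenever their charts share a point of $D$.
Since $Z$ is connected, all the families are joined.

We include among our charts finitely many in the coordinates $z'$ covering $K$, and one in the coordinates $z$ containing a relatively compact non-pluripolar part of $E$.
The inequality then follows from Proposition \ref{prop:harnack}.

For the last statement, recall that a countable union of pluripolar sets is pluripolar.
So $\sup_k|a_k|^{1/k}$ is bounded on some relatively compact non-pluripolar set, and the inequality applies.
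\end{proof}

\section{Appendices}

\subsection{Denominators of Puiseux series}

The following is a form of the classical theorems of Puiseux and Eisenstein.

\begin{lem}\label{lem:eisenstein}
Let $R$ be a domain containing $\mathbb Q$, with fraction field $L$.
Let $P\in R[[w]][T]$ be monic.
There are an integer $e\ge1$, a finite extension $L'/L$ and a nonzero element $h\in R$ with the following property.
The polynomial $P(t^e,T)$ splits over $L'[[t]]$, and for every root $\sum a_kt^k$, the elements $h^ka_k$ are integral over $R$.
\end{lem}
\begin{proof}
Every finite extension of $L((w))$ is contained in some $L'((w^{1/e}))$ with $L'/L$ finite.
This gives the splitting.
Let $R'$ be the integral closure of $R$ in $L'$, and let $\xi=\sum a_kt^k$ be a root.
Since $P$ is monic, $a_0\in R'$.

The series $\xi$ is a simple root of some iterated derivative $Q\in R[[t]][T]$ of $P(t^e,T)$ with respect to $T$.
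Let $ct^q$ be the leading term of $Q'(\xi)$.
Write $\xi=\sum_{k\le q}a_kt^k+t^q\eta$, with $\eta\in tL'[[t]]$.
We expand the equation $Q(\xi)=0$ in powers of $\eta$, and divide it by $ct^{2q}$.
We obtain a finite sum
\[\eta=tG_0+tG_1\eta+\sum_{i\ge2}G_i\eta^i,\]
where $gG_i\in R'[[t]]$ for a single nonzero $g\in R$.
Put $t=g^2s$ and $\eta=g\zeta$.
The equation becomes
\[\zeta=s(gG_0)+gs(gG_1)\zeta+\sum_{i\ge2}g^{i-2}(gG_i)\zeta^i.\]
Since $\zeta(0)=0$, induction on the coefficients shows that $\zeta\in R'[[s]]$.
Hence $g^{2k}a_{q+k}\in R'$ for all $k\ge1$.
It remains to choose $h$ divisible by $g^2$ and by denominators of $a_1,\dots,a_q$, for each of the finitely many roots.
\end{proof}

\begin{cor}\label{cor:eisenstein}
Let $U$ be a polydisc, and let $P_1,\dots,P_N\in\cO(U)[[w]][T]$ be monic.
For every sufficiently divisible $e$, there are a nonzero $h\in\cO(U)$ and a normal finite branched covering $\widetilde U\to U$, unramified over $\{h\ne0\}$, such that each $P_\nu(z,t^e,T)$ splits with roots $\sum a_kt^k$ satisfying $h^ka_k\in\cO(\widetilde U)$.
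\end{cor}
\begin{proof}
Apply Lemma \ref{lem:eisenstein} to $\prod P_\nu$ and to the integrally closed domain $R=\cO(U)$.
Choose a primitive element of $L'/L$ which is integral over $R$.
Let $\widetilde U$ be the normalization of the hypersurface of $U\times\C$ defined by its minimal polynomial.
The elements of $R'$ define holomorphic functions on $\widetilde U$.
Finally, multiply $h$ by the discriminant of the minimal polynomial.
\end{proof}

\subsection{Two forms of the maximum principle}

Both of the following lemmas are standard.

\begin{lem}\label{lem:max}
Let $S$ be a normal complex space, $B\subset S$ a nowhere dense analytic subset, and $K\subset S$ a compact subset.
There is a compact subset $K'\subset S\setminus B$ such that $\sup_K|g|\le\sup_{K'}|g|$ for all $g\in\cO(S)$.
\end{lem}
\begin{proof}
It suffices to treat a small neighborhood of a point.
So we may assume that there is a finite branched covering $p\colon S\to U$ of a polydisc, and that $\dim U\ge1$.
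The function $v(z)=\max_{p^{-1}(z)}|g|$ is continuous and plurisubharmonic on $U$.
Every point of $U$ is the center of a small linear disc whose boundary avoids $p(B)$.
The boundaries of the nearby parallel discs remain in a compact subset of $U\setminus p(B)$.
We take its preimage for $K'$, and apply the maximum principle to $v$ on these discs.
\end{proof}

\begin{lem}\label{lem:two}
Let $G$ be a connected complex manifold, $E\subset G$ a non-pluripolar subset, and $K\subset G$ a compact subset.
There is $\delta\in(0,1]$ such that
\[\sup_Ku\le\delta\sup_Eu+(1-\delta)\sup_Gu\]
for every bounded continuous plurisubharmonic function $u$ on $G$.
\end{lem}
\begin{proof}
Suppose not.
After normalization, we obtain plurisubharmonic functions $v_j\le0$ such that $v_j\le-1$ on $E$ and $\sup_Kv_j\ge-2^{-j}$.
The plurisubharmonic functions $v\le0$ with $\sup_Kv\ge-1$ form a bounded subset of $L^1_{\mathrm{loc}}(G)$, by the compactness theorem for subharmonic functions \cite[\S3.2]{Hormander}.
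We apply this to the functions $2^jv_j$.
It follows that $\sum v_j$ is plurisubharmonic and not identically $-\infty$.
It equals $-\infty$ on $E$, which is a contradiction.
\end{proof}

\end{document}
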